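# Koblitz's conjecture in arbitrary one-parameter families, by isogeny amplification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that Koblitz's conjecture on the primality of $\#E(\mathbb F_p)$ holds on average, and for almost all members, in every non-isotrivial one-parameter family of elliptic curves over $\mathbb Q$. For primes $p\le x$, an average over $x^{7/8+\varepsilon}$ curves suffices. Earlier results used the full two-parameter family and more than $x$ curves. The main step is a local limit theorem, with a power saving, for the number of points in an arbitrary family over a finite field of large characteristic. The same method shows that Serre's obstruction for abelian threefolds is equidistributed within isogeny classes, on average. With a theorem of Ma and Yap, this proves the Ballini–Lombardo–Verzobio conjecture for curves of genus 3 over prime fields.

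## 1. Introduction

### 1.1. Previous results

For an elliptic curve $E/\mathbb Q$ and an integer $r\ge1$, put
$$M_E(N)=\#\{p:\#E(\mathbb F_p)=N\},\qquad \pi_{E,r}(x)=\#\{p\le x:\#E(\mathbb F_p)/r\text{ is a prime}\},$$
where $p$ runs over primes of good reduction. For an open subgroup $G\subset GL_2(\widehat{\mathbb Z})$, let
$$C_r(G)=\lim_{z\to\infty}\ \prod_{\ell\le z}\Big(1-\frac1\ell\Big)^{-1}\operatorname{Prob}_{\gamma\in G}\Big(v_\ell(\det(1-\gamma))=v_\ell(r)\text{ for all }\ell\le z\Big).$$
Suppose $E$ has no complex multiplication, and let $G_E$ be its adelic Galois image. Koblitz's conjecture [Kob], as refined by Zywina [Z1], predicts that
$$\pi_{E,r}(x)=(C_r(G_E)+o(1))\,\frac{x}{\log^2x}.$$

The best asymptotic results I know of are averages over boxes in the two-parameter family $Y^2=X^3+aX+b$.

- Balog, Cojocaru and David [BCD] proved the conjecture on average, for $r=1$, when both sides of the box exceed $x^\varepsilon$ and their product exceeds $x\log^{10}x$. They obtained it for almost all curves in boxes with somewhat more than $x^2$ members. See [DKS] for another proof and [AP] for primes in progressions.
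- David and Smith [DS] showed that the average of $M_E(N)$ is asymptotic to $K^*(N)/\log N$, assuming a conjecture on primes in short intervals. Here
$$K^*(N)=\frac N{\varphi(N)}\prod_{\ell\nmid N}\Big(1-\frac{\left(\frac{N-1}{\ell}\right)^2\ell+1}{(\ell-1)^2(\ell+1)}\Big)\prod_{\ell\mid N}\Big(1-\frac1{\ell^{v_\ell(N)}(\ell-1)}\Big).$$
Martin, Pollack and Smith [MPS] showed that this is consistent with [BCD]. Chandee, David, Koukoulopoulos and Smith [CDKS] removed the hypothesis for almost all $N$, for the average over all curves modulo $p$.

These averages rest on Deuring's formula for the number of *all* curves over $\mathbb F_p$ with a given trace. The formula has analogues for families over modular curves. It does not say how many of those curves lie in a family such as $Y^2=X^3+X+t$.

For a general family, the theorems of Deligne and Chebotarev describe the trace only in long intervals and to small moduli. For individual traces there are upper bounds [CH, SS]. Katz [Ka] treats modular families and leaves the general case open.

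### 1.2. Results over $\mathbb Q$

Let $E_t:Y^2=X^3+A(t)X+B(t)$, with $A,B\in\mathbb Z[t]$, be any elliptic curve over $\mathbb Q(t)$ with nonconstant $j$-invariant. Let $G\subset GL_2(\widehat{\mathbb Z})$ be the image of the absolute Galois group of $\mathbb Q(t)$; it is open. The finitely many singular fibres are always omitted. An *interval* $I$ is a set of $|I|$ consecutive integers.

**Theorem 1.** *Fix $r\geq1$ and $\varepsilon>0$.*

*(a) As $x\to\infty$, uniformly over intervals with $|I|\ge x^{7/8+\varepsilon}$,*
$$\frac1{|I|}\sum_{t\in I}\pi_{E_t,r}(x)=(C_r(G)+o(1))\frac{x}{\log^2x}.$$

*(b) There is an $x_0$ such that, for every $T\ge3$, all but at most $\varepsilon T$ integers $|t|\le T$ satisfy*
$$\Big|\pi_{E_t,r}(x)-C_r(G_{E_t})\frac{x}{\log^2x}\Big|\le\frac{\varepsilon x}{\log^2x}\qquad\text{for all }x_0\le x\le \frac{T}{\log^3T}.$$

**Theorem 2.** *Suppose the geometric monodromy group of the family is $SL_2(\widehat{\mathbb Z})$, as it is for $Y^2=X^3+X+t$. Fix $\varepsilon,C>0$. If $|I|\ge x^{7/8+\varepsilon}$, then*
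$$\sum_{2\le N\le x}\Big|\frac1{|I|}\sum_{t\in I}M_{E_t}(N)-\frac{K^*(N)}{\log N}\Big|\ll\frac{x}{\log^Cx}.$$

### 1.3. The local limit theorem

Both theorems come from a substitute for Deuring's formula. Let $k=\mathbb F_q$ have characteristic $p$, and write $a(E)=q+1-\#E(k)$. Put
$$h_q(a)=\sum_{E/k,\ a(E)=a}\frac1{\#\operatorname{Aut}_kE}.$$
If $a^2<4q$, and $p\nmid a$ or $q=p$, this is half the Hurwitz class number of $4q-a^2$. In all cases $h_q(a)\ll\sqrt q\log^2q$; see [Sc].

A *family of complexity at most $D$* is an elliptic curve $\mathcal E$ over a smooth geometrically connected curve $U/k$, with nonconstant $j$, such that $\deg j$, the genus of $U$ and the number of geometric punctures of $U$ are at most $D$.

Since $SL_2(\widehat{\mathbb Z})$ is topologically finitely generated, there is an $M=M(D)\ge2$ such that every open subgroup of index at most $2D$ contains the kernel of reduction modulo $M$. For $p\nmid m$, consider the action of $\pi_1(U)$ on $\mathcal E[m]$. Let $H(m)\subset SL_2(\mathbb Z/m)$ be the geometric monodromy group. Let $F(m)\subset GL_2(\mathbb Z/m)$ be the image of the elements lying over the Frobenius automorphism of $\bar k$. It is a coset of $H(m)$.

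Write $\mathbb Z_M=\prod_{\ell\mid M}\mathbb Z_\ell$ and $\mathbb Q_M=\prod_{\ell\mid M}\mathbb Q_\ell$. If $a^2\ne4q$, the matrices over $\mathbb Q_M$ with trace $a$ and determinant $q$ form one conjugacy class. Restrict its invariant measure to the integral matrices, and normalize to get a probability measure $\mathbf P_{a,q}$. Define
$$\rho(a)=[SL_2(\mathbb Z/M):H(M)]\cdot\mathbf P_{a,q}\big(\gamma\bmod M\in F(M)\big),$$
and put $\rho(a)=1$ if $a^2=4q$. Thus $\rho\ll_D1$, and $\rho=1$ identically when the geometric monodromy is full.

**Theorem 3.** *Let $\mathcal E/U$ have complexity at most $D$, and let $p\ge p_0(D)$. Put $N(a)=\#\{t\in U(k):a(\mathcal E_t)=a\}$. Then*
$$\sum_{a\in\mathbb Z}|N(a)-\rho(a)h_q(a)|\ll_D q^{11/12}\log q.\tag{1}$$
*Suppose also that $q=p$ and $U\subset\mathbb A^1$. For an interval $I$, let $N_I(a)$ count the $t\in I$ that reduce into $U(k)$ and have $a(\mathcal E_t)=a$. Then*
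$$\sum_{a\in\mathbb Z}\Big|N_I(a)-\frac{|I|}pN(a)\Big|\ll_D|I|^{1/3}p^{7/12}\log p.\tag{2}$$

In particular, $N(a)=\rho(a)h_q(a)+O(q^{11/24})$ for all but $O(q^{11/24}\log q)$ of the roughly $4\sqrt q$ integers in the Hasse range. Complexity is unchanged by extending $k$. So (1) also applies to a *single* elliptic curve over a function field of large characteristic. There it counts the places of degree $n$ at which the reduction has $N$ points, for almost all $N$, as $n\to\infty$.

### 1.4. Curves of genus 3

Only about half of the principally polarized abelian threefolds over $\mathbb F_q$ are Jacobians. This is Serre's obstruction. For an isogeny class $\mathcal C$ of abelian threefolds over $\mathbb F_q$, let $\mathsf A(\mathcal C)$ count the principally polarized varieties in $\mathcal C$. Let $\mathsf J(\mathcal C)$ count the smooth genus 3 curves with Jacobian in $\mathcal C$. Both counts are weighted by $1/\#\mathrm{Aut}$.

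**Theorem 4.** *As $q\to\infty$ through odd prime powers,*
$$\sum_{\mathcal C}|\mathsf J(\mathcal C)-\mathsf A(\mathcal C)|=o(q^6).$$
*In particular, a random principally polarized abelian threefold over $\mathbb F_q$ is isogenous to a Jacobian with probability $1-o(1)$.*

Ballini, Lombardo and Verzobio [BLV] conjectured that the distribution of the trace of a random genus $g$ curve is asymptotic, in total variation, to a product of local densities. Ma and Yap [MY], who correct the local factors, proved the analogue over $\mathbb F_p$ for principally polarized abelian varieties. They deduced the conjecture for $g=2$. For $g=3$, Serre's obstruction limited them to the distribution symmetrized under $a\mapsto-a$. Their theorem and Theorem 4 give the conjecture for $g=3$ in their formulation.

### 1.5. Method and scope

Any function of $\#E(k)$, however irregular, is invariant under isogeny. To show that a function $f$ is nearly orthogonal to all such functions, we average $f$ over many Hecke operators and apply Cauchy–Schwarz. The irregular function disappears, leaving point counts on curves. This is modelled on the orthogonality criterion for multiplicative functions of Daboussi, Kátai and Bourgain–Sarnak–Ziegler [BSZ].

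It remains to show that the non-congruence part of a family does not correlate with its Hecke translates. For this we adapt an argument of Serre on non-congruence subgroups [Th].

Koblitz's conjecture for a prescribed curve over $\mathbb Q$ is not proved here. Nor do Theorems 2 and 3 give an asymptotic for a prescribed $N$ or $a$.

We use standard facts on modular curves [KM], including Igusa's theorem that their geometric monodromy is the full $SL_2$ away from $p$. The letters $\ell,\ell',p$ denote primes. Implied constants may depend on $D$, and in §5 on the family and on $r$.

## 2. Amplification by isogenies

Consider the isomorphism classes of principally polarized abelian varieties of a fixed dimension over $k$. Give the class of $E$ the mass $1/\#\operatorname{Aut}E$, and let $\langle\,,\rangle$ and $\|\cdot\|$ be the resulting inner product and norm. For squarefree $n$ prime to $p$, define
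$$T_nf(E)=\sum_Kf(E/K),$$
where $K$ runs over the $k$-rational maximal isotropic subgroups of $E[n]$. For elliptic curves these are the cyclic subgroups of order $n$.

We have
$$\langle T_nf,f'\rangle=\sum_{(E,K)}\frac{f(E/K)\overline{f'(E)}}{\#\operatorname{Aut}(E,K)}.\tag{3}$$
The involution $(E,K)\mapsto(E/K,E[n]/K)$ shows that $T_n$ is self-adjoint. Also $T_\ell T_{\ell'}=T_{\ell\ell'}$ for $\ell\ne\ell'$. Put $w_\ell=T_\ell1$ and
$$\mathcal D(f)=\sum_{\mathcal C}|\langle f,1_{\mathcal C}\rangle|,$$
where $\mathcal C$ runs over isogeny classes.

**Lemma 5.** *Let $\mathcal L$ be a nonempty finite set of primes other than $p$. Put $\mathcal T=|\mathcal L|^{-1}\sum_{\ell\in\mathcal L}T_\ell$ and $w=\mathcal T1$. Then*
$$\mathcal D(f)\le\|1\|\,\|\mathcal Tf\|+\|f\|\,\|w-1\|.$$

*Proof.* Choose $u$, constant on isogeny classes, with $|u|\le1$ and $\mathcal D(f)=\langle f,u\rangle$. Isogeny invariance gives $\mathcal Tu=wu$. Hence
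$$\langle f,u\rangle=\langle\mathcal Tf,u\rangle+\langle f,(1-w)u\rangle.$$
Now apply Cauchy–Schwarz. ∎

Until §6 the dimension is one. Let $\mathcal M$ be the moduli stack of elliptic curves. Then $\|1\|^2=q$, and isogeny classes correspond to traces. Write $1_a$ for the indicator function of trace $a$.

**Proposition 6.** *Let $q$ be large, let $q^{7/8}\le X\le q$, and put $L=X^{1/3}q^{-1/6}$. Let $\mathcal L$ be the set of primes other than $p$ in $(L,2L]$. Suppose that $f\ll1$, that $\|f\|^2\ll X$, and that*
$$\langle T_nf,f\rangle\ll n\sqrt q\log^2q$$
*whenever $n$ is a product of two distinct primes of $\mathcal L$. Then $\mathcal D(f)\ll X^{1/3}q^{7/12}\log q$.*

*Proof.* Note that $q^{1/8}\le L\le q^{1/6}$. We have $w_\ell(E)\le2$ unless Frobenius is scalar on $E[\ell]$, in which case $w_\ell(E)=\ell+1$. Let $m_\ell$ be the mass of the curves with scalar Frobenius.

There are at most two possible scalars. For each, the corresponding curves, equipped with a basis of $E[\ell]$ of prescribed Weil pairing, are the rational points of a twist of $Y(\ell)$. This curve has genus $O(\ell^3)$. Weil's bound gives
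$$m_\ell\ll\ell^{-3}(q+\ell^3\sqrt q)\ll q\ell^{-3}.$$

Use $|T_\ell f|^2\le w_\ell\,T_\ell(|f|^2)$ and separate the scalar locus. This gives
$$\|T_\ell f\|^2\ll\ell^2m_\ell+\langle w_\ell,|f|^2\rangle\ll \ell^2m_\ell+\|f\|^2\ll X.$$
In the same way, $\|w_\ell\|^2\ll q$. Expanding the square, we obtain
$$\|\mathcal Tf\|^2\ll\frac{X\log q}L+L^2\sqrt q\log^2q.$$

For $n=\ell$ or $n=\ell\ell'$ we have $\langle T_n1,1\rangle=\#Y_0(n)(k)=q+O(n\sqrt q)$. Therefore
$$\|w-1\|^2\ll\frac{q\log q}L+L^2\sqrt q.$$
Since $X/L=L^2\sqrt q=X^{2/3}q^{1/6}$, Lemma 5 finishes the proof. ∎

## 3. Hecke translates of non-congruence local systems

In this section we work over $\bar k$. Local systems have coefficients in $\overline{\mathbb Q}_2$.

Let $J\subset\bar k$ be finite, and let $\mathcal M^\circ\subset\mathcal M$ be the locus $j\notin J$. Let $\mathcal K$ be the kernel of the surjection
$$\pi_1(\mathcal M^\circ_{\bar k})\longrightarrow\prod_{\ell\ne p}SL_2(\mathbb Z_\ell).$$
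Let $\mathcal M_0(n)$ be the stack of cyclic $n$-isogenies. For $p\nmid n$ it is connected, and the source and target maps $\alpha,\beta:\mathcal M_0(n)\to\mathcal M$ are finite étale. Put $\mathcal X_n=\alpha^{-1}\mathcal M^\circ\cap\beta^{-1}\mathcal M^\circ$.

**Proposition 7.** *Let $\ell,\ell',p$ be distinct primes greater than $5$, with $p>12|J|+12$, and let $n=\ell\ell'$. Let $V$ be a local system on $\mathcal M^\circ_{\bar k}$ whose monodromy group is finite of order prime to $pn$. If $V^{\mathcal K}=0$, then*
$$\operatorname{Hom}_{\mathcal X_n}(\alpha^*V,\beta^*V)=0.$$

*Proof.* The group $SL_2(\mathbb Z/m)$ is generated by elements of order dividing $m$, so it has no nontrivial quotient of order prime to $m$. This gives the following observation.

$(*)$ If a group surjects onto $SL_2(\mathbb Z/m)$ and onto a finite group of order prime to $m$, then the kernel of the first map surjects onto the second group.

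*Step 1: irreducible constituents.* The image of $\pi_1(\mathcal X_n)$ under $\alpha$ contains the kernel of $\pi_1(\mathcal M^\circ_{\bar k})\to SL_2(\mathbb Z/n)$. By passing to dual isogenies, the same holds for $\beta$. By $(*)$, irreducible constituents of $V$ remain irreducible under both pullbacks. If the proposition fails, there are therefore irreducible constituents $V_1,V_2$ of $V$ with
$$\alpha^*V_1\cong\beta^*V_2.\tag{4}$$

*Step 2: $V_1$ and $V_2$ are unramified on $\mathcal M$.* Let $J_i\subset J$ be the set where $V_i$ ramifies, as a local system on the stack. Since $\alpha$ and $\beta$ are étale, (4) shows that every cyclic $n$-isogeny $E\to E'$ satisfies
$$j(E)\in J_1\iff j(E')\in J_2.$$

Given $\ell$-isogenies $E\to E_1\leftarrow E''$, compose both with one $\ell'$-isogeny $E_1\to E'$. We find that $j(E)\in J_1$ if and only if $j(E'')\in J_1$. So $J_1$ is closed under paths of even length in the $\ell$-isogeny graph.

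The supersingular graph is connected and not bipartite [Pi], and it has at least $\lfloor p/12\rfloor>|J|$ vertices. So $J_1$ contains no supersingular point.

An ordinary curve $E$ has more than $\ell^{2i}$ cyclic subgroups of order $\ell^{2i}$. For a fixed $E''$, the lattice $\operatorname{Hom}(E,E'')$ has rank at most two, so it contains $O_{E,E''}(\ell^i)$ elements of degree $\ell^{2i}$. Thus even paths from $E$ reach infinitely many curves, and $J_1$ contains no ordinary point. Hence $J_1=\varnothing$, and then $J_2=\varnothing$.

*Step 3: lifting to characteristic zero.* Consider the modular curves for $\Gamma_1(5)$ and $\Gamma_1(5)\cap\Gamma_0(n)$ over the Witt ring $W(\bar k)$, and embed $W(\bar k)$ in $\mathbb C$. The maps $\alpha$ and $\beta$ lift to
$$(E,P,K)\mapsto(E,P),\qquad (E,P,K)\mapsto(E/K,n^{-1}P).$$
On the upper half-plane these are $z\mapsto z$ and $z\mapsto nz$.

Each of these curves is the complement of an étale divisor in a smooth proper curve over $W(\bar k)$. By Grothendieck's specialization theorem [SGA1, XIII], the local systems with finite monodromy of order prime to $p$ are the same over $\bar k$, over $W(\bar k)$ and over $\mathbb C$. These identifications are compatible with pullback.

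Thus $V_1,V_2$ give representations $\sigma_1,\sigma_2$ of $\Gamma_1(5)$, with finite images of order prime to $pn$. Put $\delta_m=\operatorname{diag}(m,1)$. By (4), we may identify the two representation spaces so that
$$\sigma_1(\gamma)=\sigma_2(\delta_n\gamma\delta_n^{-1})\qquad\text{for }\gamma\in\Gamma_1(5)\cap\Gamma_0(n).\tag{5}$$

*Step 4: the congruence subgroup property.* Put $\Gamma=\Gamma_1(5)\cap\Gamma_0(\ell')$ and $\Gamma'=\delta_\ell^{-1}\Gamma\delta_\ell$. Then $\Gamma\cap\Gamma'=\Gamma_1(5)\cap\Gamma_0(n)$. Let $\widetilde\Gamma\subset SL_2(\mathbb Z[1/\ell])$ be defined by the same congruences modulo $5\ell'$ as $\Gamma$. It is dense in $SL_2(\mathbb Q_\ell)$, so by [Se2, II.1.4],
$$\widetilde\Gamma=\Gamma*_{\Gamma\cap\Gamma'}\Gamma'.$$

We have $\delta_n\Gamma'\delta_n^{-1}=\delta_{\ell'}\Gamma\delta_{\ell'}^{-1}\subset\Gamma_1(5)$. By (5), the representation $\sigma_1$ of $\Gamma$ and the representation $\gamma\mapsto\sigma_2(\delta_n\gamma\delta_n^{-1})$ of $\Gamma'$ glue to a representation of $\widetilde\Gamma$.

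The intersection $\Gamma\cap\Gamma'$ contains the kernels of $\Gamma\to SL_2(\mathbb F_\ell)$ and of $\Gamma'\cong\Gamma\to SL_2(\mathbb F_\ell)$. By $(*)$, the groups $\Gamma$, $\Gamma'$ and $\Gamma\cap\Gamma'$ all have the same image. So the glued representation has finite image.

Every subgroup of finite index in $SL_2(\mathbb Z[1/\ell])$ is a congruence subgroup [Me, Se1]. Hence $\sigma_1$ is trivial on a principal congruence subgroup $\Gamma(mp^i)$, with $5\mid m$ and $p\nmid m$. By $(*)$ it is trivial on $\Gamma(m)$. Specializing again, $V_1$ becomes trivial on $Y(m)_{\bar k}$. So $\mathcal K$ acts trivially on $V_1$, contrary to $V^{\mathcal K}=0$. ∎

## 4. Proof of Theorem 3

Put $d=\deg j$, and take $p$ large in terms of $D$. Define
$$\nu(E)=\sum_{t\in U(k)}\#\operatorname{Isom}_k(\mathcal E_t,E).$$
Then $0\le\nu\le6d$ and $\langle\nu,1_a\rangle=N(a)$.

Let $J$ consist of $0$, $1728$, the finite branch values of $j$, and the finite values of $j$ at the punctures. Riemann–Hurwitz gives $|J|\ll1$. If $U^\circ$ is the preimage of $\mathcal M^\circ$, then $U^\circ\to\mathcal M^\circ$ is finite étale of degree $2d$. Its geometric fibre $\Sigma$ over $E$ consists of the pairs $(t,\phi)$ with $\phi:\mathcal E_t\cong E$.

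In particular, the geometric monodromy group of $\mathcal E$ has index at most $2d$ in $\prod_{\ell\ne p}SL_2(\mathbb Z_\ell)$. It therefore contains the kernel of reduction modulo $M$. Write $H=H(M)$ and $F=F(M)=H\gamma_0$.

### 4.1. The congruence part

Decompose the permutation representation of $\pi_1(\mathcal M^\circ)$ as
$$\mathbb Q^\Sigma=\mathbb Q^{\mathcal K\backslash\Sigma}\oplus V,\qquad V^{\mathcal K}=0.\tag{6}$$
The representation $V$ is self-dual, and its image has order dividing $(2d)!$.

For a primitive $M$th root of unity $\zeta$, put
$$\nu_\zeta(E)=\frac1{|H|}\#\{\text{bases }\iota\text{ of }E[M]\text{ with Weil pairing }\zeta:\ \iota^{-1}\mathrm{Fr}_E\,\iota\in F\}.$$

Let $U'$ be the geometric component of the scheme of bases of $\mathcal E[M]$ that contains the basis used to define $H$ and $F$. It is an $H$-torsor over $U_{\bar k}$, with constant Weil pairing $\zeta_0$. Frobenius carries $U'$ to $U'\gamma_0$.

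The map $(t,\phi)\mapsto\phi(U'_t)$ induces a surjection from $\mathcal K\backslash\Sigma$ to the set of $H$-orbits of bases of $E[M]$ with pairing $\zeta_0$. Both sets have size $[SL_2(\mathbb Z/M):H]$, so this is a bijection. Under it, Frobenius acts by $\iota H\mapsto\mathrm{Fr}_E\,\iota\gamma_0^{-1}H$, which has $\nu_{\zeta_0}(E)$ fixed points. So (6) gives
$$\nu(E)-\nu_{\zeta_0}(E)=\operatorname{tr}(\mathrm{Fr}_E\mid V)\qquad\text{for }E\in\mathcal M^\circ(k).\tag{7}$$

The next lemma is a lattice count in the style of Langlands and Kottwitz; compare [AG].

**Lemma 8.** *For all but $O(\log q)$ values of $a$, we have $\langle\nu_{\zeta_0},1_a\rangle=\rho(a)h_q(a)$.*

*Proof.* Discard the $a$ with $a^2=4q$. Among those with $a^2<4q$, discard the ones with $\mathbb Q(\sqrt{a^2-4q})\subset\mathbb Q(\mu_M)$. An imaginary quadratic field contains $O(\log q)$ integers of norm $q$, so we have discarded $O(\log q)$ values.

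For a remaining $a$ with $a^2<4q$, every unit class modulo $M$ contains a prime $\ell\nmid q(a^2-4q)$ that splits in $\mathbb Q(\sqrt{a^2-4q})$. On the isogeny class of trace $a$ we then have $w_\ell=2$. An $\ell$-isogeny raises the Weil pairing to the $\ell$th power, so $T_\ell\nu_{\zeta^\ell}=2\nu_\zeta$ on this class. Pairing with $1_a$ and using self-adjointness shows that $\langle\nu_\zeta,1_a\rangle$ is independent of $\zeta$.

We may therefore average over $\zeta$. It now suffices to prove the following claim. Choose $E$ of trace $a$ with probability proportional to its mass, and choose a Haar-random basis of its Tate module over $\mathbb Z_M$. Then the matrix of Frobenius has law $\mathbf P_{a,q}$.

Fix $E_0$ of trace $a$ and a basis of its Tate module, in which Frobenius has matrix $\gamma$. Put $\Lambda=(\operatorname{End}_kE_0\otimes\mathbb Z[1/M])^\times$. Consider the pairs consisting of a curve $E$, isogenous to $E_0$ by an isogeny of degree dividing a power of $M$, and a basis of its Tate module. The correspondence between isogenies and Frobenius-stable lattices identifies the isomorphism classes of these pairs with
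$$\Lambda\backslash\{g\in GL_2(\mathbb Q_M):g^{-1}\gamma g\text{ is integral}\}.$$

Normalize Haar measure so that $GL_2(\mathbb Z_M)$ has volume one. The pairs with a given $E$ then have measure $1/\#\operatorname{Aut}E$. The group $\Lambda$ is discrete and centralizes $\gamma$. So the pushforward of this finite measure under $g\mapsto g^{-1}\gamma g$ is a multiple of the invariant measure on the conjugacy class, restricted to integral matrices. This holds for every $E_0$, which proves the claim. ∎

### 4.2. Proof of (1)

Put $f=\nu-\nu_{\zeta_0}$, and let $n=\ell\ell'$ be as in Proposition 6 with $X=q$. The points of $\mathcal M_0(n)(k)$ outside $\mathcal X_n$ have mass $O(n)$. By (3) and (7), $\langle T_nf,f\rangle$ equals, up to $O(n)$, the weighted sum over $\mathcal X_n(k)$ of the trace function of
$$\mathcal F=\alpha^*V\otimes\beta^*V.$$

Adding a basis of the $3$-torsion gives a $GL_2(\mathbb F_3)$-torsor $\widetilde X_n\to\mathcal X_n$. Here $\widetilde X_n$ is a smooth affine modular curve with genus and number of punctures $O(n)$. The groups $H_c^i(\mathcal X_{n,\bar k},\mathcal F)$ are the invariants of $GL_2(\mathbb F_3)$ in the corresponding groups for $\widetilde X_n$.

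We have $H^0_c=0$. Proposition 7 and the self-duality of $V$ give $H_c^2=0$. The sheaf $\mathcal F$ is tame and has bounded rank, so the Euler characteristic formula on $\widetilde X_n$ gives $\dim H^1_c\ll n$. The trace formula and the Riemann hypothesis for curves now give
$$\langle T_nf,f\rangle\ll n\sqrt q.$$

By Proposition 6, $\mathcal D(f)\ll q^{11/12}\log q$. The exceptional traces in Lemma 8 contribute $O(\sqrt q\log^3q)$. This proves (1).

### 4.3. Proof of (2)

Removing complete residue systems, we may assume $|I|\le p$. The bound is trivial if $|I|<p^{7/8}$, so assume $|I|\geq p^{7/8}$. Write $e(z)=e^{2\pi iz}$. On $\mathbb F_p$ we have
$$1_I(t)-\frac{|I|}p=\sum_{b\ne0}c_b\,e(bt/p),\qquad\sum_{b\neq 0}|c_b|\ll\log p.$$
Put
$$f_b(E)=\sum_{t\in U(k)}e(bt/p)\,\#\operatorname{Isom}_k(\mathcal E_t,E),\qquad f=\sum_{b\ne0}c_bf_b.$$
Then $f\ll1$ and $\|f\|^2\ll|I|$, and $\mathcal D(f)$ is the left side of (2). By Proposition 6 with $X=|I|$, it suffices to prove
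$$\langle T_nf_b,f_{b'}\rangle\ll n\sqrt p\qquad(b,b'\ne0)\tag{8}$$
for the relevant $n$. These satisfy $p^{1/4}<n\le4p^{1/3}$.

Let
$$Z_n=U^\circ\times_{\mathcal M^\circ}\mathcal X_n\times_{\mathcal M^\circ}U^\circ.$$
This smooth curve parametrizes pairs $t_1,t_2\in U^\circ$ together with a cyclic $n$-isogeny $\mathcal E_{t_1}\to\mathcal E_{t_2}$. By (3),
$$\langle T_nf_b,f_{b'}\rangle=\sum_{Z_n(k)}e\Big(\frac{bt_2-b't_1}p\Big)+O(n).$$
The cover $Z_n\to\mathcal X_n$ is tame, finite étale and of bounded degree. Pulling it back to $\widetilde X_n$ shows that the Betti numbers of $Z_n$ are $O(n)$. The function $bt_2-b't_1$ has degree $O(n)$, which is less than $p$.

Suppose this function were constant on a geometric component. On that component, $\bar k(t_1)=\bar k(t_2)$ would contain both $j(t_1)$ and $j(t_2)$. The modular polynomial of level $n$ is irreducible in characteristic $p$, so $j(t_2)$ has degree $(\ell+1)(\ell'+1)$ over $\bar k(j(t_1))$. This exceeds $d=[\bar k(t_1):\bar k(j(t_1))]$, a contradiction.

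Weil's bound for exponential sums on curves now gives (8). ∎

## 5. Prime orders

Return to the family of §1.2, and put $\mathfrak d=4A^3+27B^2$. We use two quoted results.

**(Z)** (Zywina [Z2, Theorem 1.15].) There is an integer $i_0$ such that $[G:G_{E_t}]=i_0$ for a set of integers $t$ of density one.

**(K)** (Koukoulopoulos [Kou]; see [CDKS, Lemma 2.6].) Fix $\varepsilon>0$ and $C\geq 1$. If $2\le Y\le x$ and $1\le R^2\le Yx^{-1/6-\varepsilon}$, then
$$\int_x^{2x}\sum_{m\le R}\max_{(b,m)=1}\Big|\sum_{\substack{u<p\le u+Y\\p\equiv b\ (m)}}\log p-\frac Y{\varphi(m)}\Big|\,du\ll\frac{xY}{\log^Cx}.$$

Result (Z) is needed only to replace $C_r(G)$ by $C_r(G_{E_t})$ in Theorem 1(b).

Choose $D$ to bound the complexity of the reduction of the family modulo every large prime. Enlarge $D$ so that $G$, and $G_{E_t}$ for a density-one set of $t$, meet $SL_2(\widehat{\mathbb Z})$ in index at most $2D$. Write $N_p$, $\rho_p$, $F_p$ for the objects of §1.3 attached to the reduction modulo $p$. We ignore finitely many small primes. Put
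$$\kappa_p(a)=\frac{N_p(a)}p,\qquad \kappa(p)=\sum_{a:\ (p+1-a)/r\text{ prime}}\kappa_p(a).$$

### 5.1. The constant

Put $m_0=(rM)^2$. For $\gamma\in GL_2(\widehat{\mathbb Z})$, let $\Phi_0(\gamma)=m_0/\varphi(m_0)$ if $v_\ell(\det(1-\gamma))=v_\ell(r)$ for all $\ell\mid m_0$, and let $\Phi_0(\gamma)=0$ otherwise. This depends only on $\gamma$ modulo $m_0$.

A random element of $GL_2(\mathbb F_\ell)$ with determinant $u$ has the eigenvalue $1$ with probability $(1+\epsilon_\ell(u))/\ell$, where
$$\epsilon_\ell(u)=\frac1{\ell^2-1}\quad\text{if }u\equiv1\ (\ell),\qquad\epsilon_\ell(u)=\frac1{\ell-1}\quad\text{otherwise}.$$
Define
$$\Phi(\gamma)=\Phi_0(\gamma)\prod_{\ell\nmid m_0}\Big(1-\frac{\epsilon_\ell(\det\gamma)}{\ell-1}\Big),\qquad c(p)=\Big(\mathop{\mathbb E}_{\gamma\in F_p(m_0)}\Phi_0(\gamma)\Big)\prod_{\ell\nmid m_0}\Big(1-\frac{\epsilon_\ell(p)}{\ell-1}\Big).$$
The products converge uniformly, so $\Phi$ is continuous.

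Suppose an open subgroup $G'$ contains $\prod_{\ell\nmid m_0}SL_2(\mathbb Z_\ell)$. Averaging first over that subgroup gives
$$C_r(G')=\int_{G'}\Phi,\tag{9}$$
with respect to Haar probability measure.

Fix $m$, and let $K_m$ be the field of constants of the $m$-division field over $\mathbb Q(t)$. For all large $p$, the coset $F_p(m)$ is, up to conjugacy, the fibre of $(G\bmod m)\to\operatorname{Gal}(K_m/\mathbb Q)$ over a Frobenius element at $p$. This holds because the geometric components of the division cover remain geometrically irreducible modulo large primes. Truncate the product defining $c(p)$, apply Chebotarev's theorem, and let the truncation point tend to infinity. By (9),
$$\sum_{p\le x}c(p)=(C_r(G)+o(1))\frac x{\log x}.\tag{10}$$

By Hilbert's irreducibility theorem, $G_{E_t}$ and $G$ have the same image modulo any fixed $m$ for a density-one set of $t$. So (9) and the uniform continuity of $\Phi$ show that, for every $\varepsilon>0$,
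$$|C_r(G_{E_t})-C_r(G)|<\varepsilon\quad\text{for a density-one set of integers }t.\tag{11}$$

### 5.2. The complete average

**Proposition 9.** $\displaystyle\sum_{p\le x}\kappa(p)=(C_r(G)+o(1))\frac{x}{\log^2x}$.

*Proof.* We work with $x<p\le2x$. Put $y=\log^{20}x$, let $i$ be least with $2^i\ge y$, and set
$$Q=8M^{i+1},\qquad R=4y^3Q.$$
Thus $R=(\log x)^{O(1)}$.

Let $\theta(n)=\log n$ for prime $n$, and $\theta(n)=0$ otherwise. With $c_s$ denoting the Ramanujan sum, we use the standard approximation
$$\lambda(n)=\sum_{s\le R}\frac{\mu(s)}{\varphi(s)}c_s(n).$$
Extend these functions by zero to non-integers, and put $\eta(n)=\theta(n/r)-\lambda(n/r)$. Then $\eta\ll R$. By the large sieve, $\sum_{n\le3x}\eta(n)^2\ll x\log x$.

*Step 1: approximation of $\kappa_p$ by periodic functions.* Put $\Delta=a^2-4p$. For $\Delta<0$, the class number formula gives
$$h_p(a)=\frac{\sqrt{-\Delta}}{2\pi}S(\Delta),\qquad S(\Delta)=\sum_{\substack{f^2\mid\Delta\\ \Delta/f^2\equiv0,1\ (4)}}\ \sum_{n\ge1}\frac1{fn}\Big(\frac{\Delta/f^2}n\Big).$$
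Let $S_y$ be the part with $f,n\le y$. We claim that
$$\sum_{-8x\le\Delta<0}|S(\Delta)-S_y(\Delta)|\ll xy^{-1/2}\log x.\tag{12}$$

The terms with $f>y$ contribute $O(xy^{-2}\log x)$. By Pólya–Vinogradov, the terms with $n>Z=x^{2/3}$ contribute $O(x^{5/6}\log x)$. For the rest, let $d$ run over negative discriminants with $|d|\le X\le 8x$. Expanding the square gives
$$\sum_d\Big|\sum_{y<n\le Z}\frac1n\Big(\frac dn\Big)\Big|^2\ll X\sum_{m>y}\frac{\tau(m^2)}{m^2}+Z\log x\ll\frac{X\log^2y}y+Z\log x.$$
Here we separated the pairs with $n_1n_2=m^2$ and applied Pólya–Vinogradov to the others. Take $X=8x/f^2$, apply Cauchy–Schwarz, and sum over $f\le y$. This proves (12).

Put $\rho_p^\sharp(a)=\rho_p(a)$ if $\ell^i\nmid\Delta$ for all $\ell\mid M$, and $\rho_p^\sharp(a)=0$ otherwise. We check that $\rho_p^\sharp$ has period $Q$. Suppose we are in the first case and $a'\equiv a\pmod Q$. Then $a'^2-4p=u^2\Delta$ for some $u\in1+4M\mathbb Z_M$. The map
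$$\gamma\longmapsto u\gamma+\tfrac12(a'-ua)$$
is a conjugation-equivariant bijection between the classes with invariants $(a,p)$ and $(a',p)$. It preserves integrality in both directions and is the identity modulo $M$. So $\rho_p(a')=\rho_p(a)$.

Define
$$W_p(a)=\frac{\sqrt{\max(0,4p-a^2)}}{2\pi p},\qquad\kappa_p^\sharp(a)=W_p(a)\rho_p^\sharp(a)S_y(\Delta).$$
Each $\Delta$ arises from $O(\sqrt x)$ pairs $(p,a)$. Only $O(x/y)$ values of $\Delta$ are divisible by some $\ell^i$ with $\ell\mid M$. So (1) and (12) give
$$\sum_{p,a}|\kappa_p(a)-\kappa_p^\sharp(a)|\ll x\log^{-9}x.$$

Both $\kappa_p$ and $\kappa_p^\sharp$ are $O(x^{-1/2}\log^2x)$. Also, over the Hasse range, $\sum_{p,a}\eta(p+1-a)^2\ll x^{3/2}\log x$. By Cauchy–Schwarz,
$$\sum_{p,a}|\kappa_p(a)-\kappa_p^\sharp(a)|\,|\eta(p+1-a)|\ll x\log^{-3}x.\tag{13}$$

*Step 2: primes against periodic functions.* As in [DKS], we use primes in almost all short intervals. Put $Y=x^{1/3}$. For $m\le R$,
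$$\sum_{\substack{u<n\le u+Y\\n\equiv b\ (m)}}\lambda(n)=1_{(b,m)=1}\frac Y{\varphi(m)}+O(R^2).$$
Indeed, the terms with $s\mid m$ give the main term, and each other $s$ contributes $O(s)$. The same holds with $Y/r$ in place of $Y$. Define
$$\Xi(u)=\max_{m\le R}\max_b\Big|\sum_{\substack{u<n\le u+Y\\n\equiv b\ (m)}}\eta(n)\Big|.$$
Substituting $n=rn'$ and applying (K), we get $\int_{x/2}^{3x}\Xi(u)\,du\ll_C xY\log^{-C}x$ for every $C$.

The function $\kappa_p^\sharp$ is a sum of at most $y^2$ terms $W_p\psi$, where $\psi\ll1$ has period at most $R$. We have $W_p\ll x^{-1/2}$, and $W_p$ varies by $O(x^{-7/12})$ on an interval of length $Y$. Averaging over such intervals gives
$$\sum_aW_p(a)\psi(a)\eta(p+1-a)\ll\frac R{Y\sqrt x}\int_{|u-p|\le3\sqrt x}\Xi(u)\,du+Rx^{-1/12}.$$
Sum over $p$ and over the terms of $\kappa_p^\sharp$, and take $C$ large. Together with (13), this gives
$$\sum_{x<p\le2x}\Big|\sum_a\kappa_p(a)\eta(p+1-a)\Big|\ll x\log^{-3}x.\tag{14}$$

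*Step 3: the contribution of $\lambda$.* For $s\le R$, the division cover of level $m_0s$ over $\mathbb F_p$ is tame, with degree and genus $R^{O(1)}$. The Chebotarev theorem for function fields gives
$$\sum_a\kappa_p(a)\,c_s\Big(\frac{p+1-a}r\Big)=\mathop{\mathbb E}_{\gamma\in F_p(m_0s)}c_s\Big(\frac{\det(1-\gamma)}r\Big)+O\big(R^{O(1)}x^{-1/2}\big).$$

Write a squarefree $s$ as $s_1s_2$, with $s_1\mid m_0$ and $(s_2,m_0)=1$. The geometric monodromy group contains the kernel of reduction modulo $M$. So the expectation factors as
$$\Big(\mathop{\mathbb E}_{\gamma\in F_p(m_0)}c_{s_1}\Big(\frac{\det(1-\gamma)}r\Big)\Big)\prod_{\ell\mid s_2}\epsilon_\ell(p).$$
After multiplication by $\mu(s)/\varphi(s)$, this expression is $O(\varphi(s)^{-2})$. We may therefore extend its sum to all $s$, with error $O(1/R)$. Since
$$\sum_{s_1\mid m_0}\frac{\mu(s_1)}{\varphi(s_1)}c_{s_1}\Big(\frac{\det(1-\gamma)}r\Big)=\Phi_0(\gamma),$$
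we obtain
$$\sum_a\kappa_p(a)\lambda\Big(\frac{p+1-a}r\Big)=c(p)+O(1/R).\tag{15}$$

Finally, $\theta((p+1-a)/r)=\log x+O(1)$ whenever it is nonzero and $a$ is in the Hasse range. So (10), (14) and (15) give
$$\sum_{x<p\le2x}\kappa(p)=(C_r(G)+o(1))\frac x{\log^2x}.$$
Dyadic summation completes the proof. ∎

### 5.3. Proof of Theorem 1

The number of pairs $(t,p)$ with $t\in I$, $p\le x$ and $p\mid\mathfrak d(t)$ is
$$O(|I|\log x+x).\tag{16}$$

(a) By (2) and (16),
$$\frac1{|I|}\sum_{t\in I}\pi_{E_t,r}(x)=\sum_{p\le x}\kappa(p)+O\Big(x^{19/12}|I|^{-2/3}+\log x+\frac x{|I|}\Big).$$
For $|I|\ge x^{7/8+\varepsilon}$, the error is $O(x^{1-\delta})$ for some $\delta=\delta(\varepsilon)>0$. Now apply Proposition 9.

(b) Let $\chi_p(t)$ be the indicator that $p\nmid\mathfrak d(t)$ and $\#E_t(\mathbb F_p)/r$ is prime. The function $\chi_p-\kappa(p)$ has period $p$, mean zero, and mean square at most $\kappa(p)$. Expand it in the frequencies $b/p$ with $0<b<p$. As $p\le x$ varies, these frequencies are $x^{-2}$-spaced. The dual large sieve gives
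$$\sum_{|t|\le T}\Big|\sum_{p\le x}(\chi_p(t)-\kappa(p))\Big|^2\ll(T+x^2)\frac x{\log^2x}.$$

Fix a small $\varepsilon'>0$, and let $x\le T$ be large. By this bound, (16) and Proposition 9, the proportion of $|t|\le T$ with
$$\Big|\pi_{E_t,r}(x)-C_r(G)\frac x{\log^2x}\Big|>\frac{\varepsilon'x}{\log^2x}$$
is $O_{\varepsilon'}\big(x^{-1}\log^3x+T^{-1}x\log^2x\big)$.

Sum this over the powers $x$ of $1+\varepsilon'$ lying between $x_0/2$ and $2T/\log^3T$. The total is $O_{\varepsilon'}(x_0^{-1}\log^3x_0+1/\log T)$. We may assume $T\ge x_0$, since otherwise the assertion is empty. So the total is small when $x_0$ is large.

The monotonicity of $\pi_{E_t,r}$ handles intermediate values of $x$. Finally, (11) allows us to replace $C_r(G)$ by $C_r(G_{E_t})$. ∎

### 5.4. Proof of Theorem 2

Here $\rho_p=1$ for all large $p$. Only primes $p\le(\sqrt x+1)^2$ contribute. So (1), (2) and (16) give, for some $\delta>0$,
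$$\sum_{N\le x}\Big|\frac1{|I|}\sum_{t\in I}M_{E_t}(N)-\sum_p\frac{h_p(p+1-N)}p\Big|\ll x^{1-\delta}.$$
Since $\sum_ah_p(a)=p$, replacing the denominator $p$ by $N$ costs $O(\sqrt x)$ in total. Theorem 1.8 of [CDKS] states that, for every $C>0$,
$$\sum_{2\le N\le x}\Big|\sum_ph_p(p+1-N)-\frac{NK^*(N)}{\log N}\Big|\ll_C\frac{x^2}{\log^Cx}.$$
Partial summation finishes the proof. ∎

## 6. Proof of Theorem 4

We apply §2 in dimension three. For a principally polarized threefold $E$ over $k$, put
$$f(E)=-1+\sum_{C}\frac{\#\operatorname{Isom}_k(\operatorname{Jac}C,E)}{\#\operatorname{Aut}_kC},$$
where $C$ runs over smooth genus 3 curves over $k$. Torelli's theorem gives $|f|\le1$. Moreover, $\mathcal D(f)=\sum_{\mathcal C}|\mathsf J(\mathcal C)-\mathsf A(\mathcal C)|$.

We use the following known facts in odd characteristic.

1. The Torelli map $\mathcal M_3\to\mathcal A_3$ is a double cover of the indecomposable locus, whose complement has codimension two. It is ramified exactly along the hyperelliptic locus [OU, OS, Se3].
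2. The closure $\mathcal H$ of the hyperelliptic locus is a divisor that contains an ordinary point [GP].
3. The stack $\mathcal A_3$ is geometrically irreducible, with geometric monodromy $Sp_6(\mathbb Z/n)$ for $p\nmid n$ [FC].
4. For $\ell\ne p$, the $\ell$-power Hecke orbit of an ordinary point is Zariski dense in $\mathcal A_3$ [Ch].

By fact 1, on a dense open set $f$ is the trace function of a rank-one local system $V$ of order two, with ramification divisor $\mathcal H$.

Let $\mathcal A_0(n)$ be the stack of pairs $(E,K)$ from §2, with finite étale source and target maps $\alpha,\beta$. By fact 3 it is geometrically irreducible. Take $n=\ell\ell'$, with $\ell,\ell'$ distinct odd primes other than $p$. We claim that $\alpha^*V\otimes\beta^*V$ is geometrically nontrivial.

If it were trivial, then $\alpha^{-1}\mathcal H=\beta^{-1}\mathcal H$. As in Step 2 of Proposition 7, $\mathcal H$ would then be closed under composites of two $(\ell,\ell,\ell)$-isogenies. The union of $\mathcal H$ and its image under the correspondence $T_\ell$ would be a divisor closed under all $(\ell,\ell,\ell)$-isogenies. Chains of these isogenies generate the $\ell$-power Hecke orbit. This contradicts facts 2 and 4, and proves the claim.

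All these stacks and covers are defined over $\mathbb Z[1/2n]$, and they become schemes after adding level $4$ structure. So the Lang–Weil estimates apply uniformly in the characteristic. They give
$$\langle T_{\ell\ell'}f,f\rangle=O_{\ell,\ell'}(q^{11/2}),\qquad\langle T_n1,1\rangle=q^6+O_n(q^{11/2})\quad(n=1,\ell,\ell\ell').$$

The group $Sp_6(\mathbb F_\ell)$ has four orbits on pairs of Lagrangian subspaces. Hence
$$\|T_\ell f\|^2\le\|w_\ell\|^2\le4q^6+O_\ell(q^{11/2}).$$

Fix $s$, and let $\mathcal L$ consist of the first $s$ odd primes other than $p$. There are only finitely many possibilities for $\mathcal L$. Expanding the squares shows that both $\|\mathcal Tf\|^2$ and $\|w-1\|^2$ are at most $4q^6/s+O_s(q^{11/2})$. By Lemma 5,
$$\limsup_{q\to\infty}q^{-6}\mathcal D(f)\le4/\sqrt s.$$
Letting $s\to\infty$ proves the first assertion. For the second, restrict the sum to the classes with $\mathsf J(\mathcal C)=0$. ∎
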